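\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathcal{Z}}
\DeclareMathOperator{\tr}{tr}

\title{Feasible Efficient Estimation of\\ Multi-Period Conditional Moment Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The efficiency bound of Hansen (1985) for time series conditional moment models has been attained only in special cases. When errors overlap and are conditionally heteroskedastic, the optimal instrument has no closed form and depends non-linearly on the entire past. This paper constructs a single estimator that attains the bound for every stationary ergodic process, provided the model is smooth and identified, moments of some order above two exist, and the bound is non-singular. No mixing rate, Markov property, or smoothness of conditional moments in the conditioning variables is required. The instrument is a distance-weighted sum of past regressors, as in Integrated Conditional Moment estimation, and its weights are corrected recursively for heteroskedasticity and serial correlation. The paper also proves a convolution theorem: Hansen's bound, originally a bound for GMM estimators, applies to all regular estimators.
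\end{abstract}

\section{Introduction}

Many dynamic economic models assert that a residual cannot be predicted from information that is $q$ periods old. Euler equations with time aggregation, multi-period asset pricing relations, and regressions with overlapping forecast errors are of this kind. Every function of that information is a valid instrument, and the precision of a GMM estimator depends on which one is used. \citet{hansen85} and \citet{hho88} derived the greatest lower bound on the asymptotic covariance matrix over all such choices. With independent data, the bound has two further properties: no regular estimator improves on it \citep{chamberlain87}, and feasible estimators attain it \citep{newey90}. To the best of my knowledge, neither property has been established for the general multi-period model. The obstacle is that, for $q\geq 2$ and conditionally heteroskedastic errors, the optimal instrument is known only implicitly, through a stochastic recursion that involves the infinite past \citep{anatolyev03}. \citet{anatolyev07} surveys the problem.

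This paper establishes both properties. It (1) extends Integrated Conditional Moment (ICM hereafter) estimation with a distance kernel to the infinite past, which gives a preliminary estimator under minimal identification conditions, (2) constructs an instrument that attains Hansen's bound for any horizon $q$ and any stationary ergodic process satisfying the regularity conditions, and (3) shows that the bound is the semi-parametric efficiency bound.

The starting point is the Minimum Mean Dependence estimator (MMD hereafter) of \citet{tsyawo23}. For a linear model with independent data, he shows that minimising the Martingale Difference Divergence (MDD hereafter) of \citet{shao14} amounts to IV estimation with an instrument proportional to $\sum_j\|Z_i-Z_j\|X_j$. This instrument is relevant whenever any function of $Z$ is, and it requires no model of the first stage. The present paper uses that construction repeatedly. The conditioning variable becomes the whole discounted history, the sum runs over earlier dates only, and each regressor is corrected by a term involving the residuals of its own block of dates. The resulting recursion is a gradient descent on an observable loss. Up to a martingale and a term free of the instrument, that loss is half the squared distance between the sample moment and the unknown efficient score. The inequality governing the descent holds along every sample path, so no rate in the ergodic theorem is needed.

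Existing feasible estimators restrict either the process or the instruments. \citet{hayashi83} and \citet{hs96} treat linear models with conditionally homoskedastic errors. \citet{kuersteiner01} and \citet{wwa09} allow heteroskedasticity but optimise over instruments that are linear in lags. Non-parametric procedures cover independent data \citep{newey90,din03,bk23} or one-period restrictions with a finite-dimensional state \citep{wefelmeyer96,go12}. A slowly expanding set of instruments attains the bound for any given process by a diagonal argument, but the admissible rate of expansion then depends on that unknown process. Comparisons of GMM bounds with likelihood bounds under dependence are available for linear time series models \citep{hansen93}, Markov models \citep{wefelmeyer96,cf14}, and one-period quantile restrictions \citep{kv10}. Recent work on kernel criteria and constructed instruments includes \citet{al26}, \citet{dglp26}, and \citet{lls26}.

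Several ingredients are borrowed. ICM criteria go back to \citet{bierens82}; \citet{dl04} use them to secure global identification, and \citet{dejong96} conditions on the infinite past in a specification test. The Hilbert space description of the bound is due to \citet{hansen85} and rests on the martingale approximation of \citet{gordin69}. The descent inequality is that of \citet{zinkevich03}, and the loss resembles the variational criterion of \citet{bk23}. The use of pathwise inequalities to cover all ergodic processes comes from the prediction literature, e.g., \citet{glm99}. Fitting nuisance functions on past data in order to keep a martingale structure appears in, e.g., \citet{lvdl16}.

Section \ref{sec:est} describes the estimator, and Section \ref{sec:theory} states the results. Section \ref{sec:example} works out an example, and Section \ref{sec:concl} concludes. The appendix contains all proofs.

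\section{The Estimator}\label{sec:est}

\subsection{The model and the bound}

Let $\{W_t: t\in\mathbb{Z}\}$ be a process in $\R^{p_w}$ with law $P$, and let $\F_t\equiv\sigma(W_s:s\leq t)$. The residual $U_t(\theta)\equiv u(W_t,\ldots,W_{t-k},\theta)\in\R^r$ is a known function of the data and of $\theta\in\Theta\subset\R^p$. The sample is $W_{1-k},\ldots,W_n$. For a known horizon $q\geq1$, the model is
\begin{equation}\label{eq:model}
E[U_t(\theta_o)\mid\F_{t-q}]=0\quad a.s.
\end{equation}
Define the $r\times p$ matrix $X_t(\theta)\equiv-\partial U_t(\theta)/\partial\theta'$, and write $U_t\equiv U_t(\theta_o)$ and $X_t\equiv X_t(\theta_o)$. In the linear model, $U_t(\theta)=Y_t-X_t\theta$. Throughout, $|\cdot|$ is the Euclidean or Frobenius norm and $\|\cdot\|_a$ is the $L^a(P)$ norm.

An instrument $h_t\in\R^r$ is \emph{admissible} if it is a fixed measurable function of $(W_{t-q},W_{t-q-1},\ldots)$ with $E(h_t'U_t)^2<\infty$ and $E|X_t'h_t|<\infty$. For a matrix $H_t$ with admissible columns, define
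\[
A(H)\equiv E[H_t'X_t],\qquad \Omega(H)\equiv\sum_{|j|<q}E[H_0'U_0U_j'H_j].
\]
If $H_t$ has $p$ columns and $A(H)$ is non-singular, the associated GMM estimator satisfies, under the usual conditions,
\begin{equation}\label{eq:gmm}
\sqrt n(\hat\theta_H-\theta_o)=A(H)^{-1}n^{-1/2}\sum_{t=1}^nH_t'U_t+o_p(1).
\end{equation}
Its asymptotic covariance matrix is $V(H)\equiv A(H)^{-1}\Omega(H)A(H)'^{-1}$. Hansen's bound $V_*$ is the greatest lower bound of the matrices $V(H)$ in the positive semi-definite order.

\subsection{The MDD measure on the infinite past}

Collect the available history in the sequence
\[
Z_t\equiv\big(2^{-j}\arctan(W_{t-q-j})\big)_{j\geq0},
\]
where $\arctan$ acts element-wise. Then $\sigma(Z_t)=\F_{t-q}$, and $Z_t$ lies in the compact subset $\Z\equiv\prod_{j\geq0}[-2^{-j}\pi/2,\,2^{-j}\pi/2]^{p_w}$ of $\ell^2$. Let $\hat Z_t\in\Z$ be $Z_t$ with all entries dated before period $1$ set to zero. Then $\|Z_t-\hat Z_t\|\leq C2^{-t}$ for $t\geq1$. On $\Z$, define
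\[
K(z,z^\dagger)\equiv1+\|z\|+\|z^\dagger\|-\|z-z^\dagger\|.
\]
For a zero-mean scalar $\xi$ and an independent copy $(\xi^\dagger,Z^\dagger)$ of $(\xi,Z)$, one has $E[K(Z,Z^\dagger)\xi\xi^\dagger]=-E[\|Z-Z^\dagger\|\xi\xi^\dagger]$, which is the squared MDD. The other terms make $K-1$, and hence $K$, positive semi-definite \citep{ssgf13}.

Let $\K$ be the reproducing kernel Hilbert space of $K$, and let $\varphi(z)\equiv K(\cdot,z)$. With $\kappa^2\equiv\max_{z\in\Z}K(z,z)$,
\begin{equation}\label{eq:phi}
\|\varphi(z)\|\leq\kappa,\qquad\|\varphi(z)-\varphi(z^\dagger)\|^2=2\|z-z^\dagger\|.
\end{equation}
The defining property of the MDD survives the passage to infinitely many lags.

\begin{proposition}\label{prop:icm}
(a) For an integrable scalar $\xi$, $E[\xi\varphi(Z_t)]=0$ if and only if $E[\xi\mid\F_{t-q}]=0$ a.s.; (b) $\K$ is dense in $L^2(\nu)$ for every finite Borel measure $\nu$ on $\Z$.
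\end{proposition}

\subsection{Computation}

The estimator uses a block length $L\geq q$, a radius $R\geq1$, and a step size $\eta>0$. These are non-random and satisfy
\begin{equation}\label{eq:tuning}
L,\ R,\ n\eta\to\infty,\qquad L+R+n\eta=n^{o(1)}.
\end{equation}
For instance, $L=R=n\eta=q+\lceil\log n\rceil$ serves for all processes.

\medskip\noindent\emph{Step 1.} Let $n_0\equiv\lceil n^{2/3}\rceil$, and let $\tilde\theta$ minimise the MMD-type criterion
\[
Q_n(\theta)\equiv n_0^{-2}\sum_{s=1}^{n_0}\sum_{t=1}^{n_0}K(\hat Z_s,\hat Z_t)\,U_s(\theta)'U_t(\theta)
\]
over $\Theta$. Write $\tilde U_t\equiv U_t(\tilde\theta)$ and $\tilde X_t\equiv X_t(\tilde\theta)$.

\medskip\noindent\emph{Step 2.} Let $t_b\equiv n_0+bL$ and $m\equiv\lfloor(n-n_0)/L\rfloor$. For $b=1,\ldots,m$, block $b$ uses the dates $T_b\equiv\{t_{b-1}+q,\ldots,t_b\}$. Let $\K^{r\times p}$ be the Hilbert space of $r\times p$ matrix functions with entries in $\K$. For $f$ in this space, define
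\[
\tilde M_b(f)\equiv\sum_{t\in T_b}f(\hat Z_t)'\tilde U_t,\qquad
\tilde A_b(f)\equiv\sum_{t\in T_b}f(\hat Z_t)'\tilde X_t,\qquad
\tilde\ell_b(f)\equiv\tfrac12|\tilde M_b(f)|^2-\tr\tilde A_b(f).
\]
Starting from $f_1\equiv0$, take one projected gradient step on $\tilde\ell_b$ per block:
\begin{equation}\label{eq:update}
f_{b+1}\equiv\Pi_R\Big[f_b+\eta\sum_{s\in T_b}K(\cdot,\hat Z_s)\big(\tilde X_s-\tilde U_s\tilde M_b(f_b)'\big)\Big],
\end{equation}
where $\Pi_Rf\equiv f/\max\{1,\|f\|/R\}$. The constructed instrument is $H_t\equiv f_b(\hat Z_t)$ for $t\in T_b$.

\medskip\noindent\emph{Step 3.} With sums taken over $t\in T_1\cup\cdots\cup T_m$, the estimator is
\begin{equation}\label{eq:est}
\hat\theta_n\equiv\tilde\theta+\Big(\sum_tH_t'\tilde X_t\Big)^{-1}\sum_tH_t'\tilde U_t.
\end{equation}
Set $\hat\theta_n\equiv\tilde\theta$ if the inverse does not exist.

\medskip
In the linear model, \eqref{eq:est} is the ordinary IV estimator with instrument $H_t$. Without the projection and the term $\tilde U_s\tilde M_b(f_b)'$, the recursion gives $H_t=\eta\sum_sK(\hat Z_t,\hat Z_s)\tilde X_s$, a sum over earlier blocks. This is a one-sided version of the instrument in \citet{tsyawo23}. The additional term is what adapts the instrument to heteroskedasticity and serial correlation. For $s,t>q$, the distances obey
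\[
\|\hat Z_t-\hat Z_s\|^2=|\arctan(W_{t-q})-\arctan(W_{s-q})|^2+\tfrac14\|\hat Z_{t-1}-\hat Z_{s-1}\|^2,
\]
so Step 2 takes $O(n^2)$ operations although all lags are used.

\section{Asymptotic Theory}\label{sec:theory}

The first two conditions concern sampling and moments. The remaining two, stated below, concern identification and the bound.

\begin{assumption}\label{ass:dgp}
$\{W_t\}$ is strictly stationary and ergodic.
\end{assumption}

\begin{assumption}\label{ass:mom}
(a) $\Theta$ is compact and convex, $\theta_o$ is an interior point, and $U_t(\theta)$ is twice continuously differentiable in $\theta$ on a neighbourhood of $\Theta$; (b) for some $\delta\in(0,2]$, $EB_t^{2+\delta}<\infty$, where
\[
B_t\equiv1+\sup_{\theta\in\Theta}\big(|U_t(\theta)|+|X_t(\theta)|+|\partial X_t(\theta)/\partial\theta|\big).
\]
\end{assumption}

\noindent The estimator does not depend on $\delta$. The data may have long memory or fail to be mixing, and conditional moments may be discontinuous functions of the past.

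\subsection{Identification}

\begin{assumption}\label{ass:id}
(a) $E[U_t(\theta)\mid\F_{t-q}]=0$ a.s. if and only if $\theta=\theta_o$; (b) $E[X_t\mid\F_{t-q}]\tau=0$ a.s. implies $\tau=0$.
\end{assumption}

\noindent Part (b) is the linear completeness condition used by \citet{tsyawo23}, imposed here on the whole past. Without it, $A(H)$ is singular for every $H$. In the linear model, it implies the uniqueness required in part (a). No particular instrument is assumed to be relevant.

\begin{proposition}\label{prop:prelim}
Under Assumptions \ref{ass:dgp}--\ref{ass:id}, $|\tilde\theta-\theta_o|=O_p(n_0^{-1/2})=O_p(n^{-1/3})$.
\end{proposition}

\subsection{The efficient score}

\begin{assumption}\label{ass:bound}
There is $c>0$ such that $V(H)\geq cI_p$ for every admissible $H$ with non-singular $A(H)$.
\end{assumption}

\noindent This says that Hansen's bound is non-singular. It holds, for example, if $\Omega(h)\geq c'E|h_t|^2$ for some $c'>0$ and all admissible $h$. It does not require an optimal instrument to exist.

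Let $\mathcal{P}_t\xi\equiv E[\xi\mid\F_t]-E[\xi\mid\F_{t-1}]$. The martingale component of the moment $h_t'U_t$ is
\[
D_t(h)\equiv\sum_{j=0}^{q-1}\mathcal{P}_t(h_{t+j}'U_{t+j}).
\]
The same notation applies column by column to matrix instruments.

\begin{proposition}\label{prop:score}
Under Assumptions \ref{ass:dgp}--\ref{ass:bound}, there is a stationary, square-integrable martingale difference sequence $S_t\in\R^p$ with the following properties.
\begin{enumerate}
\item[(a)] $E[D_t(H)S_t']=A(H)$ for every admissible $H$, the matrix $J\equiv E[S_tS_t']$ is positive definite, and $V_*=J^{-1}$.
\item[(b)] Almost surely,
\begin{equation}\label{eq:identity}
E\big[U_t(S_t+S_{t-1}+\cdots+S_{t-q+1})'\mid\F_{t-q}\big]=E[X_t\mid\F_{t-q}].
\end{equation}
\item[(c)] For each $\varepsilon>0$, there is $f\in\K^{r\times p}$ such that the instrument $f(Z_t)$ satisfies $\|D_t(f)-S_t\|_2\leq\varepsilon$.
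\end{enumerate}
\end{proposition}

\noindent Part (a) is Hansen's characterisation of the bound, and \eqref{eq:identity} is its first-order condition in conditional form. The conditional form matters because it also applies to instruments that change over time and depend on the sample. It shows that the observable quantity $H_t'X_t$ can stand in for the unobservable product of the moment and the score. This is the reason for the choice of $\tilde\ell_b$.

\subsection{Asymptotic normality and covariance matrix estimation}

Define
\[
\Delta_n\equiv n^{-1/2}\sum_{t=1}^nS_t,\qquad
\hat A_n\equiv\frac1n\sum_{b=1}^m\tilde A_b(f_b),\qquad
\hat J_n\equiv\frac1n\sum_{b=1}^m\tilde M_b(f_b)\tilde M_b(f_b)'.
\]

\begin{theorem}\label{thm:main}
Under Assumptions \ref{ass:dgp}--\ref{ass:bound} and \eqref{eq:tuning}, (a) $\sqrt n(\hat\theta_n-\theta_o)=J^{-1}\Delta_n+o_p(1)$; (b) $\sqrt n(\hat\theta_n-\theta_o)\xrightarrow{d}\mathcal{N}(0,V_*)$; (c) $\hat A_n^{-1}\hat J_n\hat A_n'^{-1}\xrightarrow{p}V_*$.
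\end{theorem}

\noindent In the linear model, the matrix in part (c) is the IV covariance matrix estimator clustered by block and evaluated at the preliminary residuals. The theorem does not assert that $f_b$ converges. It is the block moments that approach the efficient score.

\subsection{Efficiency among regular estimators}

Theorem \ref{thm:main} leaves open whether some estimator outside the GMM class does better. The next result rules this out. Let $\theta_{n,\tau}\equiv\theta_o+\tau/\sqrt n$. Call the residual \emph{additive} if $U_t(\theta)=Y_t-g_t(\theta)$, where $Y_t$ is a sub-vector of $W_t$ and $g_t(\theta)$ depends only on the other elements of $W_t$ and on $W_{t-1},\ldots,W_{t-k}$.

\begin{theorem}\label{thm:conv}
Under Assumptions \ref{ass:dgp}--\ref{ass:bound}, for each $\tau\in\R^p$ and all large $n$, there is a law $P_{n,\tau}$ of $(W_t)_{t\leq n}$ with the following properties.
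\begin{enumerate}
\item[(a)] $\log(dP_{n,\tau}/dP)=\tau'\Delta_n-\tfrac12\tau'J\tau+o_p(1)$. Moreover, $e_t\equiv E_{n,\tau}[U_t(\theta_{n,\tau})\mid\F_{t-q}]$ satisfies $\max_{1\leq t\leq n}E|e_t|=o(n^{-1/2})$.
\item[(b)] If the residual is additive, there is a law $P^\dagger_{n,\tau}$, at total variation distance $o(1)$ from $P_{n,\tau}$, under which \eqref{eq:model} holds exactly at $\theta_{n,\tau}$ for $t=1,\ldots,n$.
\item[(c)] Call an estimator $\check\theta_n$ regular if $\sqrt n(\check\theta_n-\theta_{n,\tau})$ has a limit law under $P_{n,\tau}$ that does not depend on $\tau$. Then $\hat\theta_n$ and all estimators of the form \eqref{eq:gmm} are regular. The limit law of every regular estimator is the convolution of $\mathcal{N}(0,V_*)$ with some probability law. In the additive case, the same holds with $P^\dagger_{n,\tau}$ in place of $P_{n,\tau}$.
\end{enumerate}
\end{theorem}

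\noindent The alternatives perturb the transition laws over the sample period and leave the distant past unchanged. They are therefore not stationary in general. For non-additive residuals, they satisfy the model up to an error of smaller order than the perturbation of $\theta_o$.

\section{An Analytical Example}\label{sec:example}

The following design combines overlapping errors, heteroskedasticity, and identification through non-linear mean dependence alone. Let $\{v_t\}$ and $\{\epsilon_t\}$ be independent sequences of independent standard normal variables, and put $N_t\equiv(v_t^2-1)/\sqrt2$. Let $\{\sigma_t\}$ be any stationary ergodic process that is independent of both and bounded away from zero and infinity. For $|\gamma|<1$, set
\[
Y_t=\theta_oX_t+U_t,\qquad X_t=\sigma_{t-2}N_{t-2}+\epsilon_t,\qquad U_t=\sigma_{t-2}(\epsilon_t-\gamma\epsilon_{t-1}),
\]
with $W_t=(Y_t,X_t,v_t,\sigma_t)$ and $q=2$. The regressor has mean zero and is uncorrelated with $W_{t-j}$ for every $j\geq2$. Hence no instrument that is linear in lags identifies $\theta_o$. Assumption \ref{ass:id} holds nonetheless, because $E[X_t\mid\F_{t-2}]=\sigma_{t-2}N_{t-2}$.

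Write an instrument as $h_t=g_t/\sigma_{t-2}$. Then $D_t(h)=\epsilon_t(g_t-\gamma g_{t+1})$, so $\Omega(h)\geq(1-|\gamma|)^2Eg_t^2$ and Assumption \ref{ass:bound} holds. Now take
\[
g_t=\sum_{j\geq0}\gamma^jN_{t-2-j},\qquad c_t\equiv g_t-\gamma g_{t+1}=(1-\gamma^2)g_t-\gamma N_{t-1}.
\]
With $S_t=\epsilon_tc_t$, the left-hand side of \eqref{eq:identity} is $\sigma_{t-2}(E[c_t\mid\F_{t-2}]-\gamma c_{t-1})=\sigma_{t-2}N_{t-2}$. Thus $S_t$ is the efficient score, and $V_*=1/Ec_t^2=1$. For $\gamma\neq0$, the optimal instrument is non-linear in infinitely many lags. The instrument $E[X_t\mid\F_{t-2}]/\mathrm{var}[U_t\mid\F_{t-2}]$, which is optimal for one-period restrictions, gives the larger variance $1+\gamma^2$ even if it is known. The estimator \eqref{eq:est} attains the variance $1$ without using any of this structure.

\section{Conclusion}\label{sec:concl}

This paper shows that Hansen's bound for multi-period conditional moment models is attainable and cannot be improved by a regular estimator. The distance-weighted instrument of ICM estimation secures identification from the infinite past, and a recursive correction of its weights delivers efficiency.

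The results have limits. They hold for each fixed process and its contiguous alternatives, and no uniformity over ergodic processes is claimed. The conditions \eqref{eq:tuning} are asymptotic, and finite-sample performance has not been studied. Weak identification, singular bounds, and non-differentiable residuals such as those of multi-period quantile restrictions remain for future research.

\appendix
\section{Appendix: Proofs}

The constant $C$ does not depend on $n$ and may change from line to line. By the reproducing property, $|f(z)|\leq\kappa\|f\|$ for $f\in\K^{r\times p}$.

\subsection*{Proof of Proposition \ref{prop:icm}}

For a finite signed measure $\nu$ on $\Z$,
\[
\Big\|\int\varphi\,d\nu\Big\|^2=\nu(\Z)^2+\iint(K-1)\,d\nu\,d\nu,
\]
and both terms are non-negative. If $\int\varphi\,d\nu=0$, then $\nu(\Z)=0$, and consequently $\iint\|z-z^\dagger\|\,d\nu\,d\nu=0$. By \citet[Theorem 3.16]{lyons13}, this double integral is strictly negative whenever $\nu$ is the difference of two distinct probability measures with finite first moments on a separable Hilbert space. Applying this to the normalised positive and negative parts of $\nu$ shows that $\nu=0$.

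For (a), take $\nu(\cdot)=E[\xi\,1\{Z_t\in\cdot\}]$; the converse follows by iterated expectations. For (b), if $g\in L^2(\nu)$ is orthogonal to $\K$, then $\int\varphi g\,d\nu=0$, so $g=0$ $\nu$-a.e. \hfill$\square$

\subsection*{Proof of Proposition \ref{prop:prelim}}

Define the $\K^r$-valued functions
\[
\mu_n(\theta)\equiv n_0^{-1}\sum_{t=1}^{n_0}\varphi(\hat Z_t)U_t(\theta),\qquad\mu(\theta)\equiv E[\varphi(Z_t)U_t(\theta)],
\]
so that $Q_n(\theta)=\|\mu_n(\theta)\|^2$. By Proposition \ref{prop:icm}(a) and Assumption \ref{ass:id}, $\mu$ vanishes only at $\theta_o$, and its derivative there, $-E[\varphi(Z_t)X_t]$, is injective on $\R^p$. Continuity and compactness give $c_1>0$ with $\|\mu(\theta)\|\geq c_1|\theta-\theta_o|$ on $\Theta$.

By \eqref{eq:phi}, replacing $\hat Z_t$ by $Z_t$ changes $\partial\mu_n/\partial\theta'$ by at most $Cn_0^{-1}\sum_{t\geq1}2^{-t/2}B_t$, which tends to zero a.s. The ergodic theorem in a separable Hilbert space therefore gives $\partial\mu_n/\partial\theta'\to\partial\mu/\partial\theta'$ a.s. at each $\theta$. The convergence is uniform on $\Theta$, because these derivatives have Lipschitz constant $\kappa n_0^{-1}\sum_{t\leq n_0}B_t$, which is a.s. bounded. Integrating along segments,
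\[
\|\mu_n(\theta)-\mu_n(\theta_o)-\mu(\theta)\|\leq o_p(1)|\theta-\theta_o|\quad\text{uniformly on }\Theta.
\]
Since $\|\mu_n(\tilde\theta)\|\leq\|\mu_n(\theta_o)\|$, it follows that $(c_1-o_p(1))|\tilde\theta-\theta_o|\leq2\|\mu_n(\theta_o)\|$. By \eqref{eq:model}, terms of $\mu_n(\theta_o)$ that are at least $q$ periods apart are orthogonal. Hence $E\|\mu_n(\theta_o)\|^2\leq(2q-1)\kappa^2E|U_t|^2/n_0$, which completes the proof. \hfill$\square$

\subsection*{Proof of Proposition \ref{prop:score}}

For admissible $h$, \eqref{eq:model} gives $h_t'U_t=\sum_{j=0}^{q-1}\mathcal{P}_{t-j}(h_t'U_t)$. For integers $i$ and $l\geq q$, the two sums below therefore differ by at most $q^2$ terms of the form $\mathcal{P}_s(h_t'U_t)$, and
\begin{equation}\label{eq:gordin}
\Big\|\sum_{t=i+q}^{i+l}h_t'U_t-\sum_{t=i+1}^{i+l}D_t(h)\Big\|_2\leq q^2\|h_0'U_0\|_2.
\end{equation}
Dividing by $\sqrt l$ and letting $l\to\infty$ shows that $\Omega(H)=E[D_0(H)D_0(H)']$.

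\medskip\noindent\textbf{Part (a)}: Let $a(h)\equiv E[X_0'h_0]$. By Assumption \ref{ass:id}(b), these vectors span $\R^p$. Any $h$ with $a(h)\neq0$ is thus the first column of some admissible $H$ with non-singular $A(H)$. The first diagonal entry of $\Omega(H)=A(H)V(H)A(H)'$ gives
\[
ED_0(h)^2\geq c|a(h)|^2.
\]
Hence $D_0(h)\mapsto a(h)$ is a well-defined bounded linear map. By the Riesz representation theorem, there is $S_0$, with components in the $L^2$ closure $\mathcal{D}$ of $\{D_0(h)\}$, such that $E[S_0D_0(h)]=a(h)$ for all admissible $h$. Every element of $\mathcal{D}$ is fixed by $\mathcal{P}_0$. The time shifts $S_t$ of $S_0$ are therefore martingale differences, and $E[D_t(H)S_t']=A(H)$.

If $\tau'S_0=0$, then $\tau'a(h)=0$ for all $h$, so $\tau=0$. Thus $J$ is positive definite. Next,
\[
V(H)-J^{-1}=\mathrm{var}\big[A(H)^{-1}D_0(H)-J^{-1}S_0\big]\geq0.
\]
Along a sequence with $D_0(H)\to S_0$, both $A(H)$ and $\Omega(H)$ tend to $J$, so $V(H)\to J^{-1}$. Hence $V_*=J^{-1}$.

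\medskip\noindent\textbf{Part (b)}: For bounded $h$, use $\mathcal{P}_0S_0=S_0$ and stationarity to obtain
\[
E[X_0'h_0]=\sum_{j=0}^{q-1}E[S_0U_j'h_j]=E\Big[\sum_{j=0}^{q-1}S_{-j}U_0'h_0\Big].
\]
Since $h_0$ is an arbitrary bounded $\F_{-q}$-measurable vector, \eqref{eq:identity} follows.

\medskip\noindent\textbf{Part (c)}: Each component of $S_0$ is an $L^2$ limit of variables $D_0(h)$, and $\|D_0(h)\|_2\leq q\|h_0'U_0\|_2$. By truncation and dominated convergence, $h$ may be taken bounded. A bounded $h_0$ is a Borel function of $Z_0$. It remains to approximate its components by elements of $\K$, using Proposition \ref{prop:icm}(b) with $\nu(\cdot)=E[|U_0|^21\{Z_0\in\cdot\}]$. \hfill$\square$

\subsection*{Proof of Theorem \ref{thm:main}}

Let $M_b(f)$, $A_b(f)$, and $\ell_b(f)$ denote $\tilde M_b(f)$, $\tilde A_b(f)$, and $\tilde\ell_b(f)$ with $\theta_o$ in place of $\tilde\theta$. Put
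\[
\bar S_b\equiv\sum_{t=t_{b-1}+1}^{t_b}S_t,\qquad\beta_b\equiv\sum_{t\in T_b}B_t,\qquad\mathcal{G}_b\equiv\F_{t_b}.
\]
Then $f_b$ is $\mathcal{G}_{b-1}$-measurable, and $t-q\geq t_{b-1}$ for $t\in T_b$. Thus $H_t$ is $\F_{t-q}$-measurable with $|H_t|\leq\kappa R$, and both $M_b(f_b)$ and $\bar S_b$ are martingale differences with respect to $\mathcal{G}_b$.

For $c>0$, define the bounded martingale differences
\begin{equation}\label{eq:trunc}
S^c_t\equiv\mathcal{P}_t\big(S_t1\{|S_t|\leq c\}\big).
\end{equation}
They satisfy $|S_t^c|\leq2c$, and $\|S_t^c-S_t\|_2\to0$ as $c\to\infty$.

\medskip\noindent\textbf{Step 1 (a pathwise inequality)}: Fix $f\in\K^{r\times p}$, and let $n$ be large enough that $\|f\|\leq R$. The gradient of the convex function $\tilde\ell_b$ at $f_b$ is
\[
\nabla_b=\sum_{s\in T_b}\varphi(\hat Z_s)\big(\tilde U_s\tilde M_b(f_b)'-\tilde X_s\big),
\]
so \eqref{eq:update} reads $f_{b+1}=\Pi_R(f_b-\eta\nabla_b)$. Projection onto a ball is non-expansive. Therefore
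\[
\|f_{b+1}-f\|^2\leq\|f_b-f\|^2-2\eta\big(\tilde\ell_b(f_b)-\tilde\ell_b(f)\big)+\eta^2\|\nabla_b\|^2.
\]
Summing over $b$ gives
\[
\sum_b\big(\tilde\ell_b(f_b)-\tilde\ell_b(f)\big)\leq\frac{\|f\|^2}{2\eta}+\frac\eta2\sum_b\|\nabla_b\|^2.
\]
The first term on the right is $o(n)$ because $n\eta\to\infty$. Since $\|\nabla_b\|\leq CR\beta_b^2$ and $\delta\leq2$,
\[
\sum_b\|\nabla_b\|^2\leq CR^2L^3\sum_{t\leq n}B_t^4\leq CR^2L^3\Big(\sum_{t\leq n}B_t^{2+\delta}\Big)^{4/(2+\delta)}=O_p\big(n^{4/(2+\delta)+o(1)}\big).
\]
As $\eta=n^{-1+o(1)}$ and $4/(2+\delta)<2$, the second term is $o_p(n)$.

For every $g\in\K^{r\times p}$ with $\|g\|\leq R$, Assumption \ref{ass:mom} gives
\begin{equation}\label{eq:plug}
|\tilde M_b(g)-M_b(g)|+|\tilde A_b(g)-A_b(g)|\leq CR\beta_b|\tilde\theta-\theta_o|.
\end{equation}
Also, $|\tilde M_b(g)|$ and $|M_b(g)|$ are at most $\kappa R\beta_b$, and $\sum_b\beta_b^2\leq L\sum_{t\leq n}B_t^2=O_p(nL)$. By Proposition \ref{prop:prelim},
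\[
\sum_b\sup_{\|g\|\leq R}|\tilde\ell_b(g)-\ell_b(g)|=O_p(R^2Ln^{2/3})=o_p(n).
\]
Consequently,
\begin{equation}\label{eq:regret}
\sum_b\big(\ell_b(f_b)-\ell_b(f)\big)\leq o_p(n).
\end{equation}

\medskip\noindent\textbf{Step 2 (the loss and the score)}: Let $g_b$ be $\mathcal{G}_{b-1}$-measurable with $\|g_b\|\leq R$, and define
\[
\Xi_b(g_b)\equiv M_b(g_b)\bar S_b'-A_b(g_b).
\]
Take $t\in T_b$ and $t_{b-1}<s\leq t_b$. If $s>t$, then $g_b(\hat Z_t)'U_tS_s'$ has mean zero given $\mathcal{G}_{b-1}$, because $S_s$ is a martingale difference. If $s\leq t-q$, the same holds by \eqref{eq:model}. The remaining dates $s=t-q+1,\ldots,t$ all exceed $t_{b-1}$. By \eqref{eq:identity}, together they contribute $E[g_b(\hat Z_t)'X_t\mid\mathcal{G}_{b-1}]$. Hence $E[\Xi_b(g_b)\mid\mathcal{G}_{b-1}]=0$.

Define $\rho\in(1,2)$ by $1/\rho=1/2+1/(2+\delta)$. One has $\|M_b(g_b)\|_{2+\delta}+\|A_b(g_b)\|_{2+\delta}\leq CRL$ and $\|\bar S_b\|_2\leq C\sqrt L$. H\"older's inequality then gives $\|\Xi_b(g_b)\|_\rho\leq CRL^{3/2}$. Scalar martingale differences satisfy $E|\sum_b\xi_b|^\rho\leq2\sum_bE|\xi_b|^\rho$ \citep{vbe65}. Applying this to each entry,
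\begin{equation}\label{eq:xi}
\sum_b\Xi_b(g_b)=O_p(n^{1/\rho}RL^{3/2})=o_p(n).
\end{equation}
Expanding the square shows that
\[
\tfrac12|M_b(g_b)-\bar S_b|^2=\ell_b(g_b)-\tr\Xi_b(g_b)+\tfrac12|\bar S_b|^2.
\]
Apply this identity with $g_b=f_b$ and with $g_b=f$, and subtract. By \eqref{eq:regret} and \eqref{eq:xi},
\begin{equation}\label{eq:compare}
\sum_b|M_b(f_b)-\bar S_b|^2\leq\sum_b|M_b(f)-\bar S_b|^2+o_p(n).
\end{equation}

Given $\varepsilon>0$, choose $f$ as in Proposition \ref{prop:score}(c). By \eqref{eq:phi}, $|f(\hat Z_t)-f(Z_t)|\leq C\|f\|2^{-t/2}$. Combining this with \eqref{eq:gordin} and the orthogonality of martingale differences gives
\[
\|M_b(f)-\bar S_b\|_2\leq\varepsilon\sqrt L+C_f,
\]
where $C_f$ depends on neither $b$ nor $n$. The sum on the right of \eqref{eq:compare} thus has expectation at most $n(\varepsilon+C_fL^{-1/2})^2$. Since $L\to\infty$ and $\varepsilon$ is arbitrary, Markov's inequality yields
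\begin{equation}\label{eq:close}
\sum_b|M_b(f_b)-\bar S_b|^2=o_p(n).
\end{equation}

\medskip\noindent\textbf{Step 3 (the moment)}: Let $d_b\equiv n^{-1/2}(M_b(f_b)-\bar S_b)$. First,
\[
E\max_b|M_b(f_b)|\leq\kappa RL\,n^{1/(2+\delta)}\|B_0\|_{2+\delta}=o(\sqrt n).
\]
Second, splitting $S_t$ into $S_t^c$ and $S_t-S_t^c$ gives
\[
E\max_b|\bar S_b|\leq2cL+\sqrt n\,\|S_0-S_0^c\|_2
\]
for every $c$. Hence $E\max_b|d_b|\to0$.

Stop the martingale $\sum_bd_b$ at the first $b$ for which $\sum_{i\leq b}|d_i|^2>\varepsilon^2$. By the inequality of \citet{davis70}, a martingale has $L^1$ norm at most a constant times the expected square root of its sum of squared increments. The stopped sum therefore has $L^1$ norm at most $C(\varepsilon+E\max_b|d_b|)$. By \eqref{eq:close}, stopping occurs with probability tending to zero. Since $\varepsilon$ is arbitrary, $\sum_bd_b=o_p(1)$. The sum $\sum_b\bar S_b$ omits at most $n_0+L=o(n)$ of the terms $S_1,\ldots,S_n$, so
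\begin{equation}\label{eq:moment}
n^{-1/2}\sum_bM_b(f_b)=\Delta_n+o_p(1).
\end{equation}

\medskip\noindent\textbf{Step 4 (the Jacobian and the variance)}: Let $\bar S_b^c$ be the block sum of the $S^c_t$. The matrices
\[
\bar S_b^c(\bar S_b^{c})'-\sum_{t=t_{b-1}+1}^{t_b}S_t^c(S_t^{c})'
\]
are martingale differences bounded by $Cc^2L^2$, so their sum is $o_p(n)$. By the ergodic theorem, $n^{-1}\sum_b\bar S_b^c(\bar S_b^{c})'\xrightarrow{p}E[S_0^c(S_0^{c})']$. Replacing $S^c$ by $S$ changes both sides by at most $2\|S_0\|_2\|S_0-S_0^c\|_2$ in $L^1$. Letting $c\to\infty$ gives $n^{-1}\sum_b\bar S_b\bar S_b'\xrightarrow{p}J$.

By \eqref{eq:close} and the Cauchy--Schwarz inequality, $n^{-1}\sum_bM_b(f_b)\bar S_b'$ and $n^{-1}\sum_bM_b(f_b)M_b(f_b)'$ also converge in probability to $J$. By \eqref{eq:xi}, so does $n^{-1}\sum_bA_b(f_b)$. Finally, \eqref{eq:plug} and Proposition \ref{prop:prelim} give
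\begin{equation}\label{eq:AJ}
\hat A_n\xrightarrow{p}J,\qquad\hat J_n\xrightarrow{p}J.
\end{equation}

\medskip\noindent\textbf{Step 5 (conclusion)}: By Taylor's theorem, $|\tilde U_t+\tilde X_t(\tilde\theta-\theta_o)-U_t|\leq B_t|\tilde\theta-\theta_o|^2$. Substituting into \eqref{eq:est},
\[
\sqrt n(\hat\theta_n-\theta_o)=\hat A_n^{-1}\Big(n^{-1/2}\sum_bM_b(f_b)+O_p(Rn^{1/2}n^{-2/3})\Big).
\]
The remainder is $o_p(1)$, so part (a) follows from \eqref{eq:moment} and \eqref{eq:AJ}. The central limit theorem for stationary ergodic martingale differences \citep{billingsley61} gives $\Delta_n\xrightarrow{d}\mathcal{N}(0,J)$, which proves part (b). Part (c) follows from \eqref{eq:AJ}. \hfill$\square$

\subsection*{Proof of Theorem \ref{thm:conv}}

\textbf{Part (a)}: Use \eqref{eq:trunc} with $c=n^{1/8}$, and put $x_t\equiv\tau'S_t^c/\sqrt n$. Then $|x_t|\leq2|\tau|n^{-3/8}$ and $E[x_t\mid\F_{t-1}]=0$. For large $n$,
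\[
\frac{dP_{n,\tau}}{dP}\equiv\prod_{t=2-q}^n(1+x_t)
\]
is therefore a positive probability density on $\F_n$. Since $\|S_0^c-S_0\|_2\to0$, one has $\sum_tx_t=\tau'\Delta_n+o_p(1)$. By the ergodic theorem, also $\sum_tx_t^2=\tau'J\tau+o_p(1)$. A second-order expansion of the logarithm proves the first claim. In particular, $P_{n,\tau}$ is contiguous to $P$.

For $1\leq t\leq n$, Bayes' rule gives
\[
e_t=E\Big[U_t(\theta_{n,\tau})\prod_{j=0}^{q-1}(1+x_{t-j})\,\Big|\,\F_{t-q}\Big].
\]
The variable inside the expectation equals
\[
U_t+n^{-1/2}\Big(U_t\sum_{j=0}^{q-1}(S^{c}_{t-j})'-X_t\Big)\tau
\]
up to a remainder bounded by $CB_tc^2/n$. By \eqref{eq:model} and \eqref{eq:identity}, this expression has conditional mean zero when $S^c$ is replaced by $S$. Hence, uniformly in $t$,
\[
\sqrt n\,E|e_t|\leq q|\tau|\,\|U_0\|_2\|S_0^c-S_0\|_2+Cn^{-1/4}\to0.
\]

\medskip\noindent\textbf{Part (b)}: The residual mean $e_t$ is removed by a rare correction, a device familiar from \citet{bs56}. Let $(W_t)_{t\leq n}$ have law $P_{n,\tau}$, and let $\omega_1,\ldots,\omega_n$ be independent uniform variables on $(0,1)$, independent of $(W_t)$. Define
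\[
\pi_t\equiv\min\{1,|e_t|/\sqrt n\},\qquad O_t\equiv-(e_t/\pi_t)\,1\{\omega_t\leq\pi_t\},
\]
with $O_t\equiv0$ if $e_t=0$. Let $W_t^\dagger=W_t$ for $t\leq0$. For $t=1,\ldots,n$ in turn, obtain $W_t^\dagger$ from $W_t$ by changing only $Y_t$, so that the residual of the new series at $\theta_{n,\tau}$ equals $U_t(\theta_{n,\tau})+O_t$. Additivity makes this possible. Let $P^\dagger_{n,\tau}$ be the law of $(W_t^\dagger)$.

The new series is adapted to $\F_t^+\equiv\F_t\vee\sigma(\omega_s:s\leq t)$. Given $\F^+_{t-q}$, its residual has mean $e_t-e_t=0$. By iterated expectations, \eqref{eq:model} holds at $\theta_{n,\tau}$ with respect to the new series' own history.

The two series coincide unless some $O_t$ is non-zero. Given $\F_n$, this event has probability at most $y_n\equiv n^{-1/2}\sum_{t=1}^n|e_t|$. By part (a), $y_n\to0$ in $P$-probability, and by contiguity also in $P_{n,\tau}$-probability. The total variation distance thus tends to zero. The correction is also negligible in conditional mean square, since $n^{-1}\sum_tE[|O_t|^2\mid\F_n]\leq y_n+y_n^2$.

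\medskip\noindent\textbf{Part (c)}: By Theorem \ref{thm:main}(a), \eqref{eq:gordin}, and the martingale central limit theorem, $\sqrt n(\hat\theta_n-\theta_o)$ and the estimators \eqref{eq:gmm} are asymptotically jointly normal with $\Delta_n$ under $P$. By Proposition \ref{prop:score}(a), the asymptotic covariance with $\Delta_n$ is $I_p$ in each case. Le Cam's third lemma shows that their limit laws are shifted by exactly $\tau$ under $P_{n,\tau}$. They are therefore regular.

The convolution theorem \citep[Theorem 3.11.2]{vdvw96} states that, if the likelihood expansion in part (a) holds with $\Delta_n\xrightarrow{d}\mathcal{N}(0,J)$ and $J$ is positive definite, then the limit law of any regular estimator is the convolution of $\mathcal{N}(0,J^{-1})$ with a probability law. Here $J^{-1}=V_*$. By part (b), every statistic has the same limit law under $P^\dagger_{n,\tau}$ as under $P_{n,\tau}$. \hfill$\square$

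\end{document}
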